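\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\Boxr}{\widetilde{\square}}
\newcommand{\jr}{\langle\rho\rangle}
\newcommand{\js}{\langle\sigma\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{The lifespan of weak null quasilinear waves\\ in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
We find the time at which small solutions of the Cauchy problem in $\mathbf R^{1+2}$,
\begin{equation}\label{cauchy}
\Boxr_{g(u)}u:=g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=0,\qquad
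u\big|_{t=0}=\ve f_0,\quad \pa_tu\big|_{t=0}=\ve f_1,
\end{equation}
stop being small. Greek indices are summed over $0,1,2$ and $\pa_0=\pa_t$. The coefficients are smooth and symmetric, with $g(0)=m=\operatorname{diag}(1,-1,-1)$. The functions $f_0,f_1$ are smooth, supported in $|x|\le R$ and not both zero. We assume that the null condition fails:
\begin{equation}\label{defa}
a(\omega):=\tfrac12\,\pa_ug^{\alpha\beta}(0)\,\hat\omega_\alpha\hat\omega_\beta\not\equiv0,
\qquad \hat\omega=(1,-\omega),\quad \omega\in\mathbf S^1 .
\end{equation}
The model case is
\begin{equation}\label{model}
\pa_t^2u=(1+u)^P\triangle u,\qquad P>0 .
\end{equation}

In three space dimensions small solutions of \eqref{cauchy} are global. This was proved by Lindblad \cite{L2} for radial solutions of isotropic equations, by Alinhac \cite{A2} for isotropic equations without symmetry, and by Lindblad \cite{L3} in general. See \cite{DP,Y1} for the asymptotic behavior.

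In two dimensions the general theory of Li and Zhou \cite{LZ} gives existence for $t\le c\ve^{-2}$. Blow-up at a time of order $\ve^{-2}$ is known for generic data if the coefficients depend on $\pa u$ in a way that violates the null condition, see Alinhac \cite{A1} and Ding, Witt and Yin \cite{DWY}. It is also known for radial solutions of some equations with a semilinear term, see Li, Witt and Yin \cite{LWY}. In these cases the asymptotic equation already blows up. Yu \cite{Y2} recently proved global existence for \eqref{cauchy} when $g-m=O(u^2)$ and a sign condition holds. In \cite[Section 1.1]{Y2} he lists as open the case in which the null condition is violated only by terms $u\,\pa^2u$. Equation \eqref{cauchy} is the basic instance of that case. To our knowledge no upper bound on its lifespan was known, even for radial solutions of \eqref{model}.

The difficulty is that the asymptotic equation does not blow up. Put
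\[
x=r\omega,\qquad \sigma=t-r,\qquad s=2\ve\sqrt t .
\]
The ansatz $u=\ve t^{-1/2}U(\sigma,s,\omega)$ of H\"ormander \cite{H} leads to
\begin{equation}\label{asymp}
U_{\sigma s}+aUU_{\sigma\sigma}=0,\qquad U\big|_{s=0}=F .
\end{equation}
Here $F(\sigma,\omega)$ is the radiation field of the free wave $u_{\rm lin}$ with data $f_0,f_1$. Along the characteristics $\sigma=X(\rho,s,\omega)$, $X_s=aU$, we have
\[
U_\sigma=F_\sigma(\rho,\omega),\qquad X_\rho=e^{saF_\sigma(\rho,\omega)} .
\]
So \eqref{asymp} has global solutions growing at most exponentially, which is the weak null condition of Lindblad and Rodnianski \cite{LR}. In three dimensions $s=\ve\log t$ and this growth is harmless. In two dimensions it suggests that $|u|$ is roughly $\ve^2e^{B_*s}$, where
\begin{equation}\label{Bstar}
B_*=\max_{\sigma,\omega}\ a(\omega)F_\sigma(\sigma,\omega),
\end{equation}
and hence that $u$ becomes of size one when $B_*s=2\log(1/\ve)$. By then some characteristics have been compressed by a power of $\ve$, and the terms neglected in \eqref{asymp} are no longer small. We show that the prediction is nevertheless correct.

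Let $T_\ve(\delta)$ be the supremum of all $T$ such that \eqref{cauchy} has a smooth solution with $|u|<\delta$ on $[0,T)\times\mathbf R^2$.

\begin{theorem}\label{main}
Suppose that \eqref{defa} holds. Then $B_*>0$, and there is a $\delta_0>0$, depending on $g,f_0,f_1$, such that for every $0<\delta\le\delta_0$
\begin{equation}\label{limit}
\lim_{\ve\to0}\ \frac{\ve\sqrt{T_\ve(\delta)}}{\log(1/\ve)}=\frac1{B_*}.
\end{equation}
\end{theorem}

\begin{theorem}\label{mainmodel}
For \eqref{model} let $T_\ve$ be the supremum of all $T$ such that there is a smooth solution with $1+u>0$ on $[0,T)\times\mathbf R^2$. Then $T_\ve$ is finite for small $\ve$ and satisfies \eqref{limit}, with $B_*=\frac P2\max(-F_\sigma)$.
\end{theorem}

No symmetry or nondegeneracy of the data is assumed. Thus the theorem of \cite{L3} fails in the plane for every equation satisfying \eqref{defa} and all nontrivial data. The weak null condition improves the lifespan $\ve^{-2}$ by exactly the factor $\log^2(1/\ve)$. For general $g$, Theorem \ref{main} says that the solution either loses smoothness or reaches the fixed size $\delta$. What happens afterwards depends on $g$ away from $u=0$, and we make no claim about it. We also do not treat coefficients that depend on $\pa u$.

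The proof has three parts. Write $L=\log(1/\ve)$.

In section \ref{sec:approx} we construct an {\bf approximate solution} $u_a$ near the light cone, with an error that is an arbitrarily high power of $\ve$. We solve the eikonal and transport equations of section \ref{sec:coord} by iteration. These equations are a form of the blow-up system of \cite{A1}, and their leading part is the reduced system of \cite{Y1}. The construction works in a region
\[
s\,b(\rho)\le(2-\theta)L,
\]
where $\theta$ is small, $\rho$ labels the characteristics, and $b$ is an increasing function that touches $aF_\sigma$ from above.

In sections \ref{sec:weight} and \ref{sec:nonlin} we compare $u$ with $u_a$, using the main idea of \cite{L3}. The equation for $\psi=u-u_a$ contains the term $\psi\,\pa^2u_a$, and $\pa^2u_a$ grows exponentially in $s$. The usual Hardy inequality would therefore give a doubly exponential loss. Following \cite{A2,L3} we use a {\bf weighted energy}, with weight $e^{-\Lambda sb(\rho)}$, and a {\bf Poincar\'e lemma} in the variable $\rho$. The loss is then $e^{Cs}$, a fixed power of $\ve$, which the accuracy of $u_a$ absorbs. The same function $sb(\rho)$ serves as the weight, as the boundary of the region and as the bound for the growth of $u_a$. The interior is treated in section \ref{sec:interior}, and this gives the lower bound.

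The upper bound requires following $u$ from size $\ve^{2\theta}$ to size one, where no power of $\ve$ can be lost. Near the point where $b$ touches $aF_\sigma$ the solution is close to a linear function and its {\bf level sets are spacelike}. In sections \ref{sec:level} and \ref{sec:hodo} we use $\log u$ as time. The equation then gives two symmetric hyperbolic systems, one of them damped, whose energies together stay bounded. The last step for \eqref{model} uses that a decreasing wave speed has a good sign in the energy identity, as in Speck's work \cite{S} on the loss of hyperbolicity for large data.

\section{The equation in characteristic coordinates}\label{sec:coord}
We write $g(\xi,\xi')=g^{\alpha\beta}\xi_\alpha\xi'_\beta$. The following change of variables will be used twice.

\begin{lemma}\label{change}
In coordinates $(y^0,y^1,y^2)$ substitute $y^0=X(\rho,y^1,y^2)$, where $J=X_\rho>0$. Let $D_1,D_2$ be the derivatives at fixed $\rho$, let $D_0=0$ and $N=(1,-D_1X,-D_2X)$. If $V=\pa_0f=f_\rho/J$, then $\pa_if=N_iV+D_if$ and
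\begin{equation}\label{second}
\pa_i\pa_jf=N_iN_jV_\rho/J+N_iD_jV+N_jD_iV-VD_iD_jX+D_iD_jf .
\end{equation}
\end{lemma}
\begin{proof}
We have $\pa_i=N_iJ^{-1}\pa_\rho+D_i$ and $\pa_\rho(N_jV+D_jf)=N_jV_\rho+JD_jV$.
\end{proof}

In the coordinates $(\sigma,t,\omega)$ let $Y_1=t\pa_t=\frac s2\pa_s$ and let $Y_2=\pa_\omega$ be the angular derivative. The letter $G$ will stand for any smooth function of $(u,\sigma/t,\omega)$, defined for small $u$ and $\sigma/t$. Then
\[
\pa_\alpha=\hat\omega_\alpha\pa_\sigma+t^{-1}G_\alpha^jY_j,\qquad
m^{\alpha\beta}\pa_\alpha\pa_\beta=2\pa_\sigma\pa_t+\pa_t^2+r^{-1}\pa_\sigma-r^{-2}\pa_\omega^2 .
\]
For $u=\ve t^{-1/2}U$ it follows that $\mathcal P(U):=\ve^{-1}t^{3/2}\,\Boxr_{g(u)}u$ has the form
\begin{equation}\label{PU}
\mathcal P(U)=A^{00}U_{\sigma\sigma}+2A^{0j}Y_jU_\sigma+A^{ij}Y_iY_jU+A^0U_\sigma+A^jY_jU+AU,
\end{equation}
where $i,j\in\{1,2\}$ and
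\[
A^{00}=sU(a+uG),\quad A^{0j}=\delta^j_1+uG,\quad A^0=uG+\frac\sigma tG,\quad A^{ij},A^j,A=\frac Gt .
\]
Now substitute $\sigma=X(\rho,t,\omega)$ and take $Y_j$ at fixed $\rho$. With $J=X_\rho$ and $U_\rho=VJ$, Lemma \ref{change} gives
\begin{equation}\label{split}
\mathcal P(U)=\cE\,V_\rho/J+\cT,
\end{equation}
where
\begin{align}
\cE&=A^{00}-2A^{0j}Y_jX+A^{ij}Y_iX\,Y_jX=s\,(aU-X_s+\cR_1),\label{eik}\\
\cT&=s\,(V_s-\cR_2).\label{transp}
\end{align}
Here $s\cR_1$ is a sum of terms $G$ times one of
\begin{equation}\label{R1}
suU,\qquad u\,YX,\qquad t^{-1}YX\,YX,
\end{equation}
and $s\cR_2$ is a sum of terms $G$ times one of
\begin{equation}\label{R2}
u\,Y^{\le1}V,\qquad t^{-1}XV,\qquad t^{-1}YX\,Y^{\le1}V,\qquad t^{-1}V\,Y^2X,\qquad t^{-1}Y^{\le2}U .
\end{equation}
Since $\cE$ is the principal symbol, $\cE=tJ^2g(u)(d\rho,d\rho)$.

\section{Vector field estimates for short times}\label{sec:short}
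We recall some standard facts from \cite[Chapter 6]{H}. Smooth solutions of \eqref{cauchy} are unique and vanish for $\sigma\le-R$. They can be continued as long as $u$ stays small and its $C^2$ norm stays bounded. We have $t^{1/2}u_{\rm lin}\to F$ as $t\to\infty$, together with the $\sigma$ derivative, locally uniformly in $(\sigma,\omega)$. The function $F$ is smooth, vanishes for $\sigma\le-R$, tends to zero with $F_\sigma$ as $\sigma\to\infty$, and vanishes identically only for zero data. Since $a$ has finitely many zeros, there is an $\omega$ with $a(\omega)\ne0$ for which $F_\sigma(\cdot,\omega)$ takes both signs. Hence $B_*>0$.

Let $Z$ be any of the translations, the rotation, the Lorentz boosts and the scaling field, and set $\js=\sigma+R+2$. For $\psi$ supported in $\sigma\ge-R$ we have the Klainerman--Sobolev inequality and the Hardy inequality of \cite{L1}:
\begin{equation}\label{KS}
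(1+t)^{1/2}\js^{1/2}|\psi|\le C\sum_{|I|\le2}\|Z^I\psi\|_{L^2},\qquad
\|\psi/\js\|_{L^2}\le 2\|\pa\psi\|_{L^2}.
\end{equation}
Moreover $\js|\pa\psi|\le C\sum_{|I|=1}|Z^I\psi|$. Put
\[
t_1=(\ve L)^{-2},\qquad s_1=2\ve\sqrt{t_1}=2/L .
\]

\begin{lemma}\label{short}
For every $I$, if $\ve$ is small the solution exists for $t\le t_1$ and
\begin{equation}\label{shortdecay}
|Z^Iu|+\js|\pa Z^Iu|\le C_I\ve(1+t)^{-1/2}\js^{1/2}.
\end{equation}
The same bound holds for $u-\ve u_{\rm lin}$ with an extra factor $L^{-1}$.
\end{lemma}
\begin{proof}
Let $E=\sum_{|I|\le N}\|\pa Z^Iu\|_{L^2}$, where $N\ge8$. For $|I|\le N-2$, \eqref{KS} and integration in $\sigma$ give \eqref{shortdecay} with $E$ in place of $\ve$. While $E$ is small, commuting gives for $|I|\le N$
\[
|\Boxr_{g(u)}Z^Iu|\le C\sum\frac{|Z^{I_1}u|}{\js}\,|\pa Z^{I_2}u|,\qquad |I_1|,|I_2|\le N,\quad |I_1|+|I_2|\le N+1 .
\]
We estimate the factor of lower order pointwise and the other in $L^2$, using \eqref{KS}. The right side then has $L^2$ norm at most $C(1+t)^{-1/2}E^2$. Since $\ve\int_0^{t_1}(1+t)^{-1/2}dt\le2/L\to0$, the energy inequality and continuity give $E\le C\ve$ on $[0,t_1]$. For $|I|\le N-1$ the same bound holds for $\square Z^Iu$, so $\|\pa Z^I(u-\ve u_{\rm lin})\|_{L^2}\le C\ve/L$.
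\end{proof}

Define $F_\ve(\sigma,\omega)=\ve^{-1}t_1^{1/2}u|_{t=t_1}$ for $\sigma\le t_1/2$, and $B=a\,\pa_\sigma F_\ve$. For $r\ge t/2$ the fields $\js\pa_\sigma,Y_1,Y_2$ are combinations of the $Z$ with coefficients that are bounded with all $Z$ derivatives. Hence
\begin{equation}\label{Feps}
|\pa_\sigma^i\pa_\omega^jF_\ve|\le C_{ij}\js^{1/2-i},\qquad \max B=B_*+o(1).
\end{equation}
Also $B\to aF_\sigma$ locally uniformly. Here and below $o(1)$ refers to $\ve\to0$ with all other parameters fixed.

\section{The characteristics and the approximate solution}\label{sec:approx}
Fix $0<\kappa<B_*/4$ and $0<\theta<1/2$, and set $\lambda=\ve^{\theta/8}$. For $\rho\ge-R-1$ let
\begin{equation}\label{defb}
b(\rho)=b_0+\kappa\big(1-\jr^{-1/2}\big)+\ve^2\lambda^{-1}\jr,
\end{equation}
where $b_0$ is the least number such that $b(\rho)\ge B(\rho,\omega)$ for all $\rho\le t_1/2$ and all $\omega$. By \eqref{Feps} and the convergence of $B$,
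\begin{equation}\label{b0}
B_*-\kappa-o(1)\le b_0\le B_*+o(1).
\end{equation}
We work in the region
\[
\Omega=\{(\rho,t,\omega):\ t\ge t_1,\ \rho\ge-R-1,\ \Psi:=s\,b(\rho)\le(2-\theta)L\}.
\]
Decreasing $\rho$ or $t$, down to their lower limits, does not lead out of $\Omega$.

We write $A\les A'$ for $A\le CL^CA'$. A plain constant $C$ never contains powers of $L$. Let $\cD$ be any of $\jr\pa_\rho,Y_1,Y_2$. We say that $f\in S(M)$ if for each $I$ we have $|\cD^If|\les M$ on $\Omega$ when $\ve$ is small. Only finitely many $I$ will be needed in the end. Put
\[
n=e^{\Psi}+\jr^{1/2},\qquad v=\min(1,n/\jr).
\]
Both are nondecreasing in $s$, and $n$ is increasing in $\rho$. In $\Omega$ we have $2/L\le s\le CL$, so $t$ equals $\ve^{-2}$ up to powers of $L$, and
\begin{equation}\label{sizes}
\ve^2n\le2\ve^\theta,\qquad \ve^2\jr\les\lambda,\qquad \ve^2n\les\lambda v,\qquad \jr^{-1/2}\le v .
\end{equation}

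\begin{lemma}\label{propagator}
Suppose that $V-\pa_\rho F_\ve\in S(\lambda)$ and $h\in S(n/\jr)$. If $f_s=aVf+h$ and $f=0$ at $t=t_1$, then $f\in S(n/\jr)$.
\end{lemma}
\begin{proof}
For $s'\le s$ we have $\exp\int_{s'}^saV\le2e^{(s-s')B}$. We claim that $e^{(s-s')B}n(s')\les n(s)$. If $\jr\ge L^2$, then $s|B|\le C$ by \eqref{Feps}. Otherwise $n(s')\les e^{s'b}$, and we use $B\le b$. Duhamel's formula now gives $|f|\les n/\jr$. Commuting with $\jr\pa_\rho$ and $Y_2$ produces lower order terms with coefficients in $S(1)$, so induction gives the same bound for these derivatives. The $Y_1$ derivatives are read off from the equation.
\end{proof}

\begin{prop}\label{approx}
For every sufficiently large $k$ there are functions $X,U,V$ on $\Omega$ with $U_\rho=VX_\rho$, equal to $\rho,0,0$ for $\rho\le-R$ and to $\rho,F_\ve,\pa_\rho F_\ve$ at $t=t_1$, such that
\begin{gather}
X-\rho,\ U\in S(n),\qquad V-\pa_\rho F_\ve\in S(\lambda v),\label{classes}\\
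\cE\in S(\lambda^kn),\qquad \cT\in S(\lambda^k),\label{defects}\\
J=X_\rho=e^{(s-s_1)B}j,\qquad j-1\in S(\lambda).\label{Jac}
\end{gather}
\end{prop}
\begin{proof}
For a triple satisfying \eqref{classes} we have $V\in S(v)$ and $X/t\in S(\lambda)$. The functions $u$, $t^{-1}Y^{\le2}U$ and $t^{-1}YX$ belong to $S(\ve^2n)$. By \eqref{R1}, \eqref{R2} and \eqref{sizes},
\begin{equation}\label{contract}
\cR_1\in S(\lambda n),\qquad \cR_2\in S(\lambda v).
\end{equation}
For the same reason, if two such triples differ by elements of $S(\lambda^ln)\times S(\lambda^ln)\times S(\lambda^lv)$, then their remainders differ by elements of $S(\lambda^{l+1}n)$ and $S(\lambda^{l+1}v)$.

Given $\cR_1,\cR_2$ as in \eqref{contract}, vanishing for $\rho\le-R$, define a new triple by
\[
V_s=\cR_2,\qquad J_s=aVJ+\pa_\rho\cR_1,\qquad X=-R+\int_{-R}^\rho J,\qquad U=\int_{-R}^\rho VJ,
\]
with $V=\pa_\rho F_\ve$ and $J=1$ at $t=t_1$. Then $X_s=aU+\cR_1$, since the two sides have the same $\rho$ derivative and vanish at $\rho=-R$. Clearly $V-\pa_\rho F_\ve\in S(\lambda v)$. Lemma \ref{propagator} gives $J-1\in S(n/\jr)$, and so $VJ\in S(n/\jr)$. Integration in $\rho$ costs a factor $L$, and \eqref{classes} follows.

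Start with $\cR_1=\cR_2=0$ and iterate. Denote the difference of two consecutive triples by $\delta$, and suppose that $\delta\cR_1\in S(\lambda^ln)$ and $\delta\cR_2\in S(\lambda^lv)$. Then $\delta V\in S(\lambda^lv)$ and
\[
(\delta J)_s=aV\delta J+aJ\,\delta V+\pa_\rho\delta\cR_1,
\]
where $V$ and $J$ are taken from one or the other triple. Since $vJ\les n/\jr$, Lemma \ref{propagator} gives $\delta J\in S(\lambda^ln/\jr)$, and so $\delta X,\delta U\in S(\lambda^ln)$. Each step therefore gains a factor $\lambda$. By \eqref{eik} and \eqref{transp}, $k$ steps give \eqref{defects}.

These bounds do not yet show that $J>0$, because $e^{sB}$ may be a high power of $\ve$. However, $\cE$ depends on $\rho$ only through $U$, $X$ and $YX$, and $U_\rho=VJ$. Differentiating \eqref{eik} gives an expression that is homogeneous in $J$:
\[
\pa_\rho\cE=-2Y_1J+saVJ+S(\lambda)J+S(\lambda)YJ .
\]
We have $e^{\pm(s-s_1)B}\in S(\ve^{-C})$ with $C$ independent of $k$. For large $k$ the function $j=e^{-(s-s_1)B}J$ therefore satisfies
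\[
Y_1j=S(\lambda)j+S(\lambda)Yj+S(\lambda),\qquad j\big|_{t=t_1}=1 .
\]
If $j\in S(M)$ for a constant $M\ge1$, integration gives $j-1\in S(\lambda M)$. We start from $M=\ve^{-C}$ and reach \eqref{Jac} in finitely many steps.
\end{proof}

Since $J>0$, the equation $r=t-X$ identifies $\Omega$ with a region of space-time, on which we define $u_a=\ve t^{-1/2}U$.

\begin{cor}\label{sharp}
There are constants $C,C_i$ independent of $k$ such that, for small $\ve$,
\begin{gather}
|\pa u_a|\le C\ve t^{-1/2},\qquad |\pa^2u_a|\le\frac{C\ve t^{-1/2}}{J\jr},\qquad
|\pa_\rho\log J|\le\frac{Cs}{\jr^{3/2}}+\frac1{2\jr},\label{sharpest}\\
\ve^C\le J\le\ve^{-C},\qquad |\pa^iu_a|\le\ve^{-C_i},\qquad |\pa^i\Boxr_{g(u_a)}u_a|\le\lambda^k\ve^{-C_i}.\label{crude}
\end{gather}
Moreover $|u_a|\les\ve^\theta$, $J\,d\rho=\hat\omega+o(1)$ and $|g(u_a)(d\rho,d\rho)|\le\lambda^k\ve^{-C}$.
\end{cor}
\begin{proof}
By \eqref{Feps} and \eqref{classes}, $|V|\le C$ and $|V_\rho|\le C/\jr$. By Lemma \ref{change} and \eqref{sizes}, $\ve^{-1}t^{1/2}\pa u_a=\hat\omega V+S(\lambda)$, and $\ve^{-1}t^{1/2}\pa^2u_a$ is $O(V_\rho/J)$ plus a term that is $\les\ve^2$. The latter is admissible because $\ve^2J\jr\les\lambda$. The bounds on $J$ follow from \eqref{Jac} and \eqref{Feps}. The rest follows from \eqref{split} and \eqref{defects}, since each Cartesian derivative costs at most a fixed power of $\ve$.
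\end{proof}

\section{Weighted energy estimates and a Poincar\'e lemma}\label{sec:weight}
The two lemmas below adapt those of \cite[Sections 7 and 8]{L3}. Let $\Sigma_t\subset\mathbf R^2$ be the slice of $\Omega$ at time $t$ and put
\[
w=e^{-\Lambda\Psi},\qquad \|f\|_t^2=\int_{\Sigma_t}f^2w\,dx,\qquad \Lambda=2C/\kappa,
\]
with $C$ from \eqref{sharpest}. Note that $\ve^{2\Lambda}\le w\le1$. In this section $\psi$ is smooth and vanishes for $\rho\le-R$.

\begin{lemma}\label{energy}
There is an $M_0$ such that the following holds for large $k$. If $|u-u_a|+|\pa(u-u_a)|\le\ve^{M_0}$ in $\Omega$ up to time $t$, then
\[
\|\pa\psi\|_t\le C\|\pa\psi\|_{t_1}+C\int_{t_1}^t\Big(\frac{\ve}{\sqrt{t'}}\|\pa\psi\|_{t'}+\|\Boxr_{g(u)}\psi\|_{t'}\Big)dt'.
\]
\end{lemma}
\begin{proof}
Write $g=g(u)$. By Corollary \ref{sharp}, $g(dt,d\rho)>0$, and $|g(d\rho,d\rho)|\le\ve^7$ if $M_0$ and $k$ are large. We have $d\Psi=b\,\ve t^{-1/2}dt+sb'd\rho$, where $0<b'\le C$ and $b\,\ve t^{-1/2}\ge\ve^3$. Hence
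\[
g(d\Psi,d\Psi)\ge\tfrac12\ve^6-CL^2\ve^7>0,\qquad g(d\Psi,dt)>0 .
\]
The current $P^\alpha=2g^{\alpha\beta}\pa_\beta\psi\,\pa_t\psi-\delta^\alpha_0\,g(d\psi,d\psi)$ therefore satisfies $P^\alpha\pa_\alpha\Psi\ge0$, and $P^0$ is comparable to $|\pa\psi|^2$. Since $|\pa g|\le C\ve t^{-1/2}$,
\[
\pa_\alpha(wP^\alpha)\le w\,\pa_\alpha P^\alpha\le w\big(2|\pa_t\psi|\,|\Boxr_g\psi|+C\ve t^{-1/2}|\pa\psi|^2\big).
\]
Integrate this over $\Omega$. The flux through the boundary $\Psi=(2-\theta)L$ has the good sign.
\end{proof}

\begin{lemma}\label{poincare}
We have $\|\psi/(J\jr)\|_t\le C\|\pa\psi\|_t$.
\end{lemma}
\begin{proof}
Let $\Phi=w/(J\jr)$. Since $b'\ge\frac\kappa2\jr^{-3/2}$, \eqref{sharpest} gives
\[
-\pa_\rho\log\Phi=\Lambda sb'+\pa_\rho\log J+\jr^{-1}\ge\tfrac12\jr^{-1}.
\]
Fix $t$ and $\omega$ and integrate by parts. The boundary term has the good sign, so
\[
\int\frac{\psi^2\Phi}{\jr}\,d\rho\le-2\int\psi^2\Phi_\rho\,d\rho\le4\int|\psi\psi_\rho|\,\Phi\,d\rho .
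\]
By the Cauchy--Schwarz inequality, $\int\psi^2\jr^{-2}wJ^{-1}d\rho\le16\int\psi_\rho^2\,wJ^{-1}d\rho$. Finally $\psi_\rho=-J\pa_r\psi$, $dx=rJ\,d\rho\,d\omega$ and $r=t(1+o(1))$.
\end{proof}

\section{Energy estimates for the nonlinear problem}\label{sec:nonlin}
By construction $u=u_a$ at $t=t_1$. We first show that the time derivatives agree as well, to high order.

\begin{lemma}\label{match}
Given $M$, if $k$ is large then $|\pa^i(u-u_a)|\le\ve^M$ on $\Sigma_{t_1}$ for $i\le7$.
\end{lemma}
\begin{proof}
In this proof $\cD$ is any of $\js\pa_\sigma,Y_1,Y_2$ in the coordinates $(\sigma,t,\omega)$, and the bounds defining $S(\cdot)$ are required only on $\Sigma_{t_1}$. There $\rho=\sigma$ and $J=1$. Also $n\les\jr$, because $\Psi\le C$ if $\ve^2\jr\le\lambda$, and $n\le\jr$ otherwise. Since $Y|_\sigma=Y|_\rho-(YX)J^{-1}\pa_\rho$, Proposition \ref{approx} gives $U\in S(\js)$ and $\mathcal P(U)\in S(\lambda^k\ve^{-2})$. By Lemma \ref{short}, also $U^*=\ve^{-1}t^{1/2}u\in S(\js)$.

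Let $f=U^*-U$. Subtract the two equations \eqref{PU} and multiply by $\js$. This gives
\begin{equation}\label{diff}
\js\pa_\sigma Y_1f=\sum_{i\le2}S(1)(\js\pa_\sigma)^if+\sum_{|I|\le2}S(\lambda)\cD^If+S(\lambda^k\ve^{-4}).
\end{equation}
The first sum comes from $A^{00}U_{\sigma\sigma}$. All other terms carry a factor $u$, $\sigma/t$ or $\js/t$, or a factor $\ve t^{-1/2}\js$ from varying a coefficient.

Suppose that $f\in S(K)$ for a constant $K$. We claim that $f\in S(\lambda K+\lambda^k\ve^{-4})$. We use induction on the number $l$ of factors $Y_1$ in $\cD^I$. For $l=0$ we have $\cD^If=0$. To pass from $l$ to $l+1$, apply to \eqref{diff} a product $\cD^I$ with $l$ factors $Y_1$. The first sum is covered by the induction hypothesis and the second by $f\in S(K)$. Now integrate in $\sigma$ from $-R$, which costs a factor $L$. This proves the claim. Starting from $K=\ve^{-2}$ and repeating, we get $f\in S(\lambda^k\ve^{-4})$.
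\end{proof}

\begin{prop}\label{compare}
Given $M$, let $k$ be large and $\ve$ small. If the solution is smooth for $t<T$, then
\begin{equation}\label{close}
|\pa^i(u-u_a)|\le\ve^{M}\quad\text{in }\Omega\cap\{t<T\},\qquad i\le5 .
\end{equation}
\end{prop}
\begin{proof}
We may assume that $M\ge M_0+1$. Choose $k$ so that the data in Lemma \ref{match} and the first six derivatives of $\Boxr_{g(u_a)}u_a$ are at most $\ve^{M'}$, with $M'$ to be fixed. The constants below do not depend on $M'$ or $k$. Assume \eqref{close} up to some time. The difference $\psi=u-u_a$ satisfies
\[
\Boxr_{g(u)}\psi=-\big(g(u)-g(u_a)\big)^{\alpha\beta}\pa_\alpha\pa_\beta u_a-\Boxr_{g(u_a)}u_a .
\]
By \eqref{sharpest} and Lemma \ref{poincare},
\[
\|\Boxr_{g(u)}\psi\|_t\le C\ve t^{-1/2}\|\pa\psi\|_t+\ve^{M'-C}.
\]
Lemma \ref{energy} and Gronwall's lemma give $\|\pa\psi\|_t\le e^{Cs}\ve^{M'-C}\le\ve^{M'-C}$, since $s\le CL$. By Lemma \ref{poincare} the same bound holds for $\|\psi\|_t$.

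For $1\le i\le6$ we differentiate the equation $i$ times. In each product at most one factor carries more than four derivatives of $\psi$. By \eqref{close} and Corollary \ref{sharp},
\[
|\Boxr_{g(u)}\pa^i\psi|\le C\ve t^{-1/2}|\pa^{i+1}\psi|+\ve^{-C}\sum_{l\le i}|\pa^l\psi|+\ve^{M'} .
\]
The large coefficient multiplies only terms that have already been estimated. By induction on $i$ we get $\|\pa^i\psi\|_t\le\ve^{M'-C}$ for $i\le7$.

In the coordinates $(\rho,\omega)$ the slice $\Sigma_t$ is an interval times a circle. The interval has length at least one unless $\psi=0$ on $\Sigma_t$. Changing coordinates and removing the weight cost fixed powers of $\ve$. Sobolev's inequality thus gives $|\pa^i\psi|\le\ve^{M'-C}$ for $i\le5$. For large $M'$ this improves \eqref{close}, and the result follows by continuity.
\end{proof}

\section{Estimates in the interior}\label{sec:interior}
\begin{prop}\label{lower}
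Define $T_-$ by $2\ve\sqrt{T_-}=(2-\theta)L/(B_*+3\kappa)$. For small $\ve$ the solution is smooth for $t\le T_-$, and $\sup_{t\le T_-}|u|=o(1)$.
\end{prop}
\begin{proof}
Let $d=\kappa\lambda\ve^{-2}/4$. By \eqref{defb} and \eqref{b0}, $\Omega$ contains all points with $t_1\le t\le T_-$ and $\jr\le4d$. Since $|X-\rho|\les\ve^{\theta-2}$ and $\ve^\theta=\lambda^8$, it contains those with $-R\le\sigma\le3d$. There Proposition \ref{compare} controls $u$ for as long as it exists. In the strip $d\le\sigma\le3d$ we have $J=1+o(1)$, and \eqref{classes} gives
\begin{equation}\label{strip}
|\pa^iu|\les\lambda^8d^{-i},\qquad i\le5 .
\end{equation}
By Lemma \ref{short} the same bound holds for $t=t_1$ and all $\sigma\ge d$.

Let $\chi$ be a cutoff in $\sigma/d$ that vanishes for $\sigma\le2d$ and equals one for $\sigma\ge3d$. Let $\chi_1$ be one that vanishes for $\sigma\le d$ and equals one for $\sigma\ge2d$. Put $\tilde u=\chi u$ and $\hat u=\chi_1(1-\chi)u$. Then
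\[
\Boxr_{g(\tilde u+\hat u)}\tilde u=f:=[\Boxr_{g(u)},\chi]u,
\]
and $\hat u$ and $f$ are supported in the strip.

Take $d$ as the unit of length and time. The time interval and the radius of the supports are then $\les\lambda^{-1}$. Let $E=\sum_{1\le i\le4}\|\pa^i\tilde u\|_{L^2}$. By \eqref{strip}, the initial value of $E$ is $\les\lambda^7$. So are the $L^2$ norms of $f$ and $\hat u$ with three and four derivatives respectively. Assume that $E\le\lambda^4$. Then $|\pa\tilde u|+|\pa^2\tilde u|\le C\lambda^4$ and $|\tilde u|\les\lambda^3$. The usual energy inequality gives
\[
E(t)\le CE(t_1)+C\int_{t_1}^t\Big(\lambda^4E+\sum_{i\le3}\|\pa^if\|_{L^2}\Big)dt' .
\]
Hence $E\les\lambda^6$, which improves the assumption. So $u$ is $o(1)$ and bounded in $C^2$ everywhere, and the solution continues up to $T_-$.
\end{proof}

\section{A level set of the solution}\label{sec:level}
By the choice of $b_0$ there is a point $(\rho_0,\omega_0)$, depending on $\ve$, at which $B=b$. There $B\ge B_*-2\kappa\ge B_*/2$. By \eqref{Feps} it follows that $-R<\rho_0\le C$ and $|a(\omega_0)|\ge2a_0$, where $a_0>0$ does not depend on $\kappa,\theta,\ve$. Replacing $u$ by $-u$ changes the signs of $a$ and $F_\ve$ and leaves $B$ unchanged. We may therefore assume that $a(\omega_0)\ge2a_0$. Define
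\begin{equation}\label{defT}
2\ve\sqrt T\,B(\rho_0,\omega_0)=(2-2\theta)L,\qquad r_0=\theta^{2/3},\qquad u_0=\ve^{2\theta}.
\end{equation}

\begin{lemma}\label{level}
Let $\theta$ be small, depending on $\kappa$, and suppose that the solution is smooth for $t\le(1+4r_0)T$. For small $\ve$ there is a graph $t=\Theta_0(x)$ over the disc $|x-T\omega_0|\le r_0T$ on which $u=u_0$ and $u_t=LT^{-1}e^{-\phi}$. As functions of $x/T$,
\[
\|\phi\|_{C^3}\le C,\qquad \big\|(\Theta_0-|x|+R)/T\big\|_{C^4}\le Cu_0/L,
\]
where $C$ may depend on $\kappa$ but not on $\theta$ or $\ve$.
\end{lemma}
\begin{proof}
In this proof constants do not depend on $\theta$, and $C^l$ norms are taken in the variables $(\rho,\log t,\omega)$. Write
\[
B(\rho,\omega)-B(\rho-y,\omega)=y\,\tilde B(\rho,y,\omega).
\]
Since $B\le b$ with equality at $(\rho_0,\omega_0)$, we have $\tilde B(\rho_0,y,\omega_0)\ge\min b'\ge2c>0$ for $0\le y\le\rho_0+R+1$, the minimum being over $\rho\le\rho_0$. By \eqref{Feps} there is a neighborhood of $(\rho_0,\omega_0)$, of size independent of $\ve$ and $\theta$, in which $\tilde B\ge c$ for $0\le y\le\rho+R$. In particular $B_\rho\ge c$ there.

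Let $\mathcal N$ be the set of points with $(\rho,\omega)$ in this neighborhood and
\[
|t/T-1|\le2r_0,\qquad |\omega-\omega_0|\le2r_0,\qquad |sB/L-(2-2\theta)|\le\theta/4 .
\]
On $\mathcal N$ we have $|\rho-\rho_0|\le Cr_0$. The nonnegative function $b-B$ vanishes at $(\rho_0,\omega_0)$, so $b-B\le Cr_0^2$ on $\mathcal N$. Since $r_0^2=\theta^{4/3}$, it follows that $\mathcal N\subset\Omega$ for small $\theta$.

Put $s'=s-s_1$. In $U=\int VJ$ and $X+R=\int J$ we use \eqref{Jac} and substitute $\rho-z/s'$ for the variable of integration. This gives
\[
U=\frac{e^{s'B}}{s'}\Upsilon,\qquad X+R=\frac{e^{s'B}}{s'}\Upsilon_1,\qquad
\Upsilon=\int_0^{s'(\rho+R)}(Vj)\Big(\rho-\frac z{s'}\Big)\,e^{-z\tilde B(\rho,z/s',\omega)}\,dz,
\]
where $\Upsilon_1$ is the same integral without $V$. Differentiation produces only powers of $z$ and exponentially small boundary terms. Hence $\Upsilon$ and $\Upsilon_1$ are bounded in $C^5$, and $\Upsilon=\pa_\rho F_\ve/B_\rho+o(1)$ is bounded below by a positive constant.

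Now $u_a=2\ve^2U/s$. By Proposition \ref{compare} with $M$ large, $u/u_a=1+o(1)$ in $C^5(\mathcal N)$. Therefore
\[
L^{-1}\log u=-2+sB/L+o(1)\quad\text{in }C^5(\mathcal N).
\]
By the implicit function theorem, $u=u_0$ on a graph $\rho=\rho^*(t,\omega)$ in $\mathcal N$, with $\rho^*$ bounded in $C^5$. On this graph
\[
\frac{t-r+R}{T}=\frac{U\Upsilon_1}{T\,\Upsilon}=\frac{u_0}{L}\cdot\frac{2L}{s}\,\frac tT\,\frac{u_a}{u}\,\frac{\Upsilon_1}{\Upsilon},
\qquad
\frac{Tu_t}{L}=\frac s{2L}\,\frac Tt\,\big(\pa_\rho F_\ve+o(1)\big).
\]
The factor after $u_0/L$ is bounded in $C^4$. The last expression is bounded in $C^3$ and bounded below. Solving the first equation for $t$ proves the lemma.
\end{proof}

\section{Energy estimates with the solution as time}\label{sec:hodo}
The result of this section is local and does not involve $\ve$.

\begin{prop}\label{hodo}
Given $a_0>0$ there is a $\delta_0>0$, and given also $C_0$ there is an $\eta_0>0$, with the following property. Let $u$ be a smooth solution of $\Boxr_{g(u)}u=0$ near the cylinder $|x|\le1$, $|t|\le3$. Let $\omega(x)=(x+x_*)/|x+x_*|$, where $|x_*|\ge2$, and suppose that $a(\omega(x))\ge a_0$ for $|x|\le1$. Suppose that on a graph $t=\Theta_0(x)$, $|x|\le1$, with $|\Theta_0|\le2$, we have $u=u_0\in(0,\delta_0)$ and $u_t=\eta^{-1}e^{-\phi}$, where $\eta>0$ is a constant and
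\[
\|\phi\|_{H^3}\le C_0,\qquad \|\nabla\Theta_0-\omega\|_{H^3}\le C_0\eta u_0,\qquad \eta\big(1+\log(1/u_0)\big)\le\eta_0 .
\]
Then $u$ takes the value $\delta_0$ in the cylinder. If the equation is $\pa_t^2u=(1-u)^P\triangle u$, then $\sup u\ge1$ on the cylinder.
\end{prop}

\subsection{The equations}
Where $u_t>0$ we write $t=\Theta(u,x)$ and set
\begin{gather*}
\tau=\log u,\qquad \Theta_u=\eta e^\phi,\qquad p=D\Theta,\qquad q=p-\omega,\qquad N=(1,-p),\\
\mu=g(u)(N,N),\qquad W=\frac{\mu}{ue^\phi},\qquad N^i=g^{i\alpha}N_\alpha,\qquad \gamma^{ij}=-g^{ij}.
\end{gather*}
Here $D$ is the $x$ gradient at fixed $u$. The matrix $\gamma$ is positive definite and depends only on $\tau$. Lemma \ref{change}, with $\rho=f=u$ and $V=1/\Theta_u$, gives the first of the equations
\begin{align}
W\phi_\tau+\eta\big(2N^iD_i\phi-\gamma^{ij}D_ip_j\big)&=0,\label{h1}\\
\pa_\tau p_j-\eta ue^\phi D_j\phi&=0,\label{h2}
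\end{align}
and the second is $\pa_uD\Theta=D\Theta_u$. From the definition of $\mu$,
\begin{equation}\label{mu}
\mu_u=g'(N,N)-2\eta e^\phi N^iD_i\phi,\qquad D_j\mu=-2N^iD_ip_j,
\end{equation}
where $g'=\pa_ug$. Substituting $\mu=ue^\phi W$ and using \eqref{h1} and \eqref{h2}, we get a second system:
\begin{align}
W_\tau+W+\eta\gamma^{ij}D_ip_j&=e^{-\phi}g'(N,N),\label{h3}\\
W\pa_\tau p_j+\eta\big(2N^iD_ip_j+ue^\phi D_jW\big)&=0 .\label{h4}
\end{align}
It is needed because $\mu$ is of size $u$, and the energy of \eqref{h1}--\eqref{h2} does not control the top derivatives of $\mu/u$.

\subsection{Proof of the first assertion}
Let $\tau_0=\log u_0$ and let $\mathcal B_\tau$ be the disc of radius $1-C_*\eta(\tau-\tau_0)$. A dot denotes $D^\nu$, with $|\nu|\le3$. Put
\[
E_1=\sum_\nu\int_{\mathcal B_\tau}\Big(\dot\phi^2+\frac{\gamma^{ij}\dot q_i\dot q_j}{\mu}\Big)dx,\qquad
E_2=\sum_\nu\int_{\mathcal B_\tau}\Big(\dot W^2+\frac{W\gamma^{ij}\dot q_i\dot q_j}{ue^\phi}\Big)dx .
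\]
We assume that $\Theta$ exists over $\mathcal B_\tau$ for $\tau_0\le\tau\le\tau_1\le\log\delta_0$, and that there
\begin{equation}\label{boot}
\big|\phi-\phi|_{\tau_0}\big|\le1,\qquad a_0\le\mu/u\le4\max|a|,\qquad E_1\le M_1,\qquad E_2\le M_2 .
\end{equation}
Since $m(N,N)=-2\omega\cdot q-|q|^2$, we have
\begin{equation}\label{muu}
\mu/u=(g(u)-m)(N,N)/u-(2\omega\cdot q+|q|^2)/u .
\end{equation}
So the first two bounds in \eqref{boot} hold strictly at $\tau_0$ if $\delta_0$ and $\eta_0$ are small, and $E_1(\tau_0)+E_2(\tau_0)\le C$. Here $C$ depends only on $g,a_0,C_0$, while $C'$ may also depend on $M_1,M_2$. The discs have radius at least $1/2$ if $\eta_0$ is small. By \eqref{boot},
\[
C^{-1}\le W\le C,\qquad \|\phi\|_{H^3}+\|W\|_{H^3}+u^{-1/2}\|q\|_{H^3}\le C' .
\]
We will use $H^3\subset C^1$ and the estimate $\|[D^\nu,f]Dh\|_{L^2}\le C\|f\|_{H^3}\|h\|_{H^3}$.

{\bf Pointwise bounds.} By \eqref{h1} and \eqref{h2}, $|\phi_\tau|\le C'\eta$ and $|q_\tau|\le C'\eta u$. Hence $|\phi-\phi|_{\tau_0}|\le C'\eta_0$ and $|q|\le C'\eta u$. By \eqref{muu} and \eqref{mu}, both $\mu/u$ and $\mu_\tau/u$ equal $2a(\omega)+O(u)+O(C'\eta)$, where the constant in $O(u)$ depends only on $g$. Fix $\delta_0$ small, depending on $g$ and $a_0$. For small $\eta_0$ the first two bounds in \eqref{boot} are then improved. Moreover $\mu_\tau\ge\mu/2$ and $|\pa_\tau\gamma|=O(u)$, so
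\begin{equation}\label{mono}
\pa_\tau(\gamma/\mu)\le0 .
\end{equation}

{\bf The first energy.} Divide \eqref{h1} by $W$ and apply $D^\nu$ to it and to \eqref{h2}. With errors measured in $L^2$,
\[
\dot\phi_\tau+\eta W^{-1}\big(2N^iD_i\dot\phi-\gamma^{ij}D_i\dot q_j\big)=O(C'\eta),\qquad
\pa_\tau\dot q_j-\eta ue^\phi D_j\dot\phi=O(C'\eta u).
\]
Multiply by $\dot\phi$ and by $\mu^{-1}\gamma^{ij}\dot q_i$, and add. Since $ue^\phi/\mu=W^{-1}$, the terms with an extra derivative combine into
\[
\eta W^{-1}\big(N^iD_i\dot\phi^2-\gamma^{ij}D_i(\dot\phi\,\dot q_j)\big).
\]
Integrate by parts. The flux through $\pa\mathcal B_\tau$ is at most $C\eta$ times the energy density, so it is absorbed by the motion of the boundary if $C_*$ is large. With \eqref{mono} we obtain $dE_1/d\tau\le C'\eta$, and hence
\begin{equation}\label{E1}
E_1\le E_1(\tau_0)+C'\eta_0 .
\end{equation}

{\bf The second energy.} Apply $D^\nu$ to \eqref{h3} and \eqref{h4}. We get
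\begin{align*}
\dot W_\tau+\dot W+\eta\gamma^{ij}D_i\dot q_j&=D^\nu\big(e^{-\phi}g'(N,N)\big)+O(C'\eta),\\
W\pa_\tau\dot q_j+\eta\big(2N^iD_i\dot q_j+ue^\phi D_j\dot W\big)&=O(C'\eta\sqrt u).
\end{align*}
To see the second line, note that $[D^\nu,W]p_\tau=O(C'\eta u)$ by \eqref{h2}, and that $[D^\nu,N^i]D_iq=O(C'\sqrt u)$. Also $\omega^iD_i\omega=0$, so $N^iD_i\omega=(N^i-\omega^i)D_i\omega$ has $H^3$ norm at most $C'\sqrt u$.

Multiply by $\dot W$ and by $(ue^\phi)^{-1}\gamma^{ij}\dot q_i$, and integrate by parts as before. The function $D^\nu(e^{-\phi}g'(N,N))$ is bounded in $L^2$ by a constant $C(M_1)$ that does not depend on $M_2$. By \eqref{h3}, $|W_\tau|\le C+C'\eta$. Hence the part of $E_2$ containing $q$, and the term in which $\pa_\tau$ falls on its weight, are bounded by $C(M_1)+C'\eta$. The damping term in \eqref{h3} now gives
\begin{equation}\label{E2}
dE_2/d\tau\le-E_2+C(M_1)+C'\eta .
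\end{equation}

Choose $M_1=E_1(\tau_0)+2$, then $M_2=E_2(\tau_0)+C(M_1)+2$, and finally $\eta_0$ small. By \eqref{E1} and \eqref{E2} all bounds in \eqref{boot} are improved. Since $\Theta_u=\eta e^\phi$, the graphs stay within distance $C\eta$ of $t=\Theta_0$, hence inside the cylinder, and $u_t$ is bounded below on them. By the implicit function theorem and continuity, $\Theta$ exists and satisfies \eqref{boot} up to $u=\delta_0$.

\subsection{Proof of the second assertion}
Suppose that $u<1$ on the cylinder. Let $c=(1-u)^{P/2}$ and $\tilde p=cp$, so that $\mu=1-|\tilde p|^2$. For $\delta_0\le u<1$, equations \eqref{h1} and \eqref{h2} become
\[
\phi_u+\eta ce^\phi\mu^{-1}\big(2\tilde p\cdot D\phi-\operatorname{div}\tilde p\big)=0,\qquad
\tilde p_u=(c'/c)\,\tilde p+\eta ce^\phi D\phi .
\]
At $u=\delta_0$ the $H^3$ norms of $\phi$ and $\tilde p$ are bounded, and $|\tilde p|\le c(\delta_0)+C'\eta<1$. The coefficient $c'/c$ is unbounded, but it is negative and independent of $x$.

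As long as the $H^3$ norms are bounded and $\mu$ is bounded below, we have $\pa_u|\tilde p|^2\le C'\eta$, and so $\pa_u\mu^{-1}\le C'\eta$. On discs shrinking with speed $C_*\eta$, the computation made for $E_1$ then gives
\[
\frac d{du}\sum_\nu\int\big(\dot\phi^2+\mu^{-1}|D^\nu\tilde p|^2\big)dx\le C'\eta,
\]
uniformly in $u<1$. For small $\eta_0$ the bounds therefore persist for all $u<1$. Then $|\Theta(u,0)|\le2+C'\eta<3$ for all such $u$, and the solution takes values arbitrarily close to $1$ on the compact cylinder. This is a contradiction. \qed

\section{Proof of the theorems}\label{sec:proof}
The parameters are chosen in the order $\kappa$, $\theta$, $M$, $k$, $\ve$.

Let $\delta>0$. By Proposition \ref{lower} we have $T_\ve(\delta)\ge T_-$ for small $\ve$, and also $T_\ve\ge T_-$ for \eqref{model}. Hence the lower limit of the quotient in \eqref{limit} is at least
\[
\frac{1-\theta/2}{B_*+3\kappa}.
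\]

For the upper bound let $a_0$ be as in section \ref{sec:level}. Let $\delta_0$ be given by Proposition \ref{hodo}, small enough for both $g(u)$ and $g(-u)$. It does not depend on $\kappa$ or $\theta$. Suppose that the solution is smooth for $t\le(1+4r_0)T$, with $T$ as in \eqref{defT}. Move the origin to $(T,T\omega_0)$ and take $r_0T$ as the unit of length and time. The equation does not change, and $u$ is smooth near the cylinder of Proposition \ref{hodo}. If $\theta$ is small then $a(\omega(x))\ge a_0$ for $|x|\le1$. By Lemma \ref{level}, the bounds on $\Theta_0$ and $\phi$ hold with
\[
\eta=\frac1{r_0L}
\]
and with a constant $C_0$ that does not depend on $\theta$. Finally
\[
\eta\big(1+\log(1/u_0)\big)=2\theta^{1/3}+o(1)\le\eta_0
\]
if $\theta$ is small. So $|u|$ reaches $\delta_0$ in the cylinder. It follows that $T_\ve(\delta)\le(1+4r_0)T$ for all $\delta\le\delta_0$.

For \eqref{model} we have $a=-P/2$, so the normalization in section \ref{sec:level} replaces $u$ by $-u$. The second assertion of Proposition \ref{hodo} then contradicts $1+u>0$. Hence $T_\ve\le(1+4r_0)T$ as well.

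By \eqref{defT}, $\ve\sqrt T\le L/(B_*-2\kappa)$. The upper limit of the quotient in \eqref{limit} is therefore at most
\[
\frac{(1+4\theta^{2/3})^{1/2}}{B_*-2\kappa}.
\]
Letting first $\theta\to0$ and then $\kappa\to0$ proves Theorems \ref{main} and \ref{mainmodel}.

\begin{thebibliography}{DWY}
\bibitem[A1]{A1} S. Alinhac, \emph{Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann. of Math. 149 (1999), 97--127.
\bibitem[A2]{A2} S. Alinhac, \emph{An example of blowup at infinity for a quasilinear wave equation}, Ast\'erisque 284 (2003), 1--91.
\bibitem[DP]{DP} Y. Deng and F. Pusateri, \emph{On the global behavior of weak null quasilinear wave equations}, Comm. Pure Appl. Math. 73 (2020), 1035--1099.
\bibitem[DWY]{DWY} B. Ding, I. Witt and H. Yin, \emph{Blowup of smooth solutions for general 2-D quasilinear wave equations with small initial data}, arXiv:1307.1978.
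\bibitem[H]{H} L. H\"ormander, \emph{Lectures on nonlinear hyperbolic differential equations}, Springer, 1997.
\bibitem[LWY]{LWY} J. Li, I. Witt and H. Yin, \emph{On the blowup and lifespan of smooth solutions to a class of 2-D nonlinear wave equations with small initial data}, Quart. Appl. Math. 73 (2015), 219--251.
\bibitem[LZ]{LZ} T.-T. Li and Y. Zhou, \emph{Life-span of classical solutions to nonlinear wave equations in two space dimensions}, J. Math. Pures Appl. 73 (1994), 223--249.
\bibitem[L1]{L1} H. Lindblad, \emph{On the lifespan of solutions of nonlinear wave equations with small initial data}, Comm. Pure Appl. Math. 43 (1990), 445--472.
\bibitem[L2]{L2} H. Lindblad, \emph{Global solutions of nonlinear wave equations}, Comm. Pure Appl. Math. 45 (1992), 1063--1096.
\bibitem[L3]{L3} H. Lindblad, \emph{Global solutions of quasilinear wave equations}, Amer. J. Math. 130 (2008), 115--157.
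\bibitem[LR]{LR} H. Lindblad and I. Rodnianski, \emph{The weak null condition for Einstein's equations}, C. R. Math. Acad. Sci. Paris 336 (2003), 901--906.
\bibitem[S]{S} J. Speck, \emph{Finite-time degeneration of hyperbolicity without blowup for quasilinear wave equations}, Anal. PDE 10 (2017), 2001--2030.
\bibitem[Y1]{Y1} D. Yu, \emph{Modified wave operators for a scalar quasilinear wave equation satisfying the weak null condition}, arXiv:2002.05355.
\bibitem[Y2]{Y2} D. Yu, \emph{Global existence for a scalar quasilinear wave equation in two space dimensions beyond the cubic null condition}, arXiv:2609.14908.
\end{thebibliography}

\end{document}
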